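\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem*{problem}{Problem $\star$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\Hm}{\mathcal{H}^m}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\rr}{\varrho}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dv}{div}

\title[Phase transitions and singular minimal hypersurfaces]{Phase transitions follow every area-minimizing hypersurface to second order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The counterexamples to De Giorgi's conjecture, and to its free boundary variant, stay within distance $O(1/r)$ of the Bombieri--De Giorgi--Giusti graph. We show that in a ball, and in an averaged sense, this precision is a consequence of area-minimality alone. Let $M$ be any area-minimizing boundary, in any dimension and with any singular set. We prove that the one-dimensional profile of the distance to $M$ minimizes the Allen--Cahn energy, or its free boundary analogue, up to an error $O(\eps^4)$, and that the true minimizers lie within $O(\eps^2)$ of it in $L^1$. The constants do not depend on $M$, and the rate $\eps^2$ is optimal. The main ingredient is a stability inequality for area-minimizing boundaries, weighted by the inverse cube of the regularity scale.
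\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Our subject is the family of phase transition energies
\[
\En_\eps(u,\Omega)=\frac12\int_\Omega \eps|\nabla u|^2+\frac{W(u)}{\eps},\qquad u:\Omega\subset\R^n\to[-1,1].
\]
Here $W$ is lower semicontinuous, $W(\pm1)=0$, and for some $\alpha\in[0,2]$ and $\Lambda\ge1$,
\begin{equation}\label{W}
\Lambda^{-1}(1-t^2)^\alpha\le W(t)\le\Lambda(1-t^2)^\alpha\qquad\text{for }|t|<1 .
\end{equation}
The choice $W=(1-t^2)^2/2$ gives the Allen--Cahn equation. The choice $W=1_{(-1,1)}$ gives the free boundary problem of Kamburov \cite{K}, in which $u$ is harmonic in the interphase $\{|u|<1\}$ and $\eps|\nabla u|=1$ on its boundary.

De Giorgi conjectured that bounded monotone entire solutions of the Allen--Cahn equation are planar when $n\le8$. Savin \cite{Sa} proved this under a limit assumption, and a proof without that assumption has recently appeared in \cite{O}; see also \cite{CFFFS,GJ}. In dimension nine, del Pino, Kowalczyk and Wei \cite{PKW} built a counterexample along the minimal graph of Bombieri, De Giorgi and Giusti (BdGG). Kamburov did the same for the free boundary problem, with the aim of isolating the geometric ingredients behind such examples. His solution differs from the truncated signed distance to the graph by $O(1/r)$ at distance $r$ from the axis. Rescaled to unit size, this is an error of order $\eps^2$, far smaller than the width $\eps$ of the interphase.

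Both constructions depend on detailed asymptotics of the graph and on explicit supersolutions for its Jacobi operator. It is natural to ask how much of that is needed.

\begin{problem}
Let $M$ be an arbitrary area-minimizing hypersurface, possibly singular. Do phase transitions follow $M$ with precision $\eps^2$?
\end{problem}

For general $M$, the theorems of Modica \cite{Mo} and Caffarelli--C\'ordoba \cite{CC} give convergence of the interfaces, but no rate. The second-order results known to us require regularity. The constructions in \cite{PR} start from a smooth nondegenerate hypersurface. Those in \cite{PW,LWW} use cones with an isolated singularity. The estimates in \cite{WW,An} concern regions where the layers are graphs.

In dimensions $n\ge8$, these methods meet a real obstacle. As the computation in \cite{K} shows, the interface feels a force proportional to $\eps^2H_3$, where $H_3$ is the sum of the cubes of the principal curvatures. This force is unbounded near the singular set. Moreover, the tangent cones are not known to be unique, strictly stable or strictly minimizing.

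We answer Problem $\star$ in the affirmative, in balls and in $L^1$. Put $q=\sqrt W$, and define $s$ and $\Phi$ by
\begin{equation}\label{center}
s'=1/q,\qquad \int_{-1}^1 s\,q\,dt=0,\qquad \Phi'=q .
\end{equation}
The one-dimensional profile $g$ is the inverse of $s$, extended by $\pm1$. For Allen--Cahn, $g(z)=\tanh(z/\sqrt2)$. For the free boundary problem, $g(z)=\max\{-1,\min\{z,1\}\}$ and $\Phi(u)=u$.

Throughout, $E$ minimizes perimeter in $B_{10}\subset\R^n$, $M=\del E\cap B_{10}$ contains the origin, and $d$ is the signed distance to $M$, positive in $E$. The \emph{ansatz} is
\[
v_\eps=g(d/\eps).
\]

\begin{theorem}\label{main}
Let $n\ge2$ and $0<\eps<1$. There are $c,C>0$, depending only on $n,\alpha,\Lambda$, such that the following holds for every $H^1$ function $u$ with $|u|\le1$ and $u=v_\eps$ outside $B_1$:
\begin{equation}\label{mainineq}
\En_\eps(u,B_1)-\En_\eps(v_\eps,B_1)\ \ge\ c\int_{-1}^1\big|\{u>t\}\sd\{v_\eps>t\}\big|^2q(t)\,dt-C\eps^4 .
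\end{equation}
In particular, every minimizer $u_\eps$ with this boundary data satisfies
\begin{equation}\label{rate}
0\le\En_\eps(v_\eps,B_1)-\En_\eps(u_\eps,B_1)\le C\eps^4,\qquad
\int_{B_1}|\Phi(u_\eps)-\Phi(v_\eps)|\le C\eps^2 .
\end{equation}
\end{theorem}

The rate cannot be improved.

\begin{prop}\label{sharp}
If $H_3$ does not vanish identically on the regular part of $M\cap B_1$, then
\[
\liminf_{\eps\to0}\ \eps^{-2}\int_{B_1}|\Phi(u_\eps)-\Phi(v_\eps)|>0 .
\]
\end{prop}

This applies, for instance, to the minimizing cone over $S^2\times S^4$ in $\R^8$. Scaling Theorem \ref{main} with $\eps=1/R$ gives the precision of \cite{K}, on average.

\begin{coro}
Let $M\ni0$ be any area-minimizing boundary in $\R^n$, such as an entire minimal graph or a minimizing cone. If $R>1$ and $u_R$ minimizes $\En_1(\cdot,B_R)$ with boundary data $g(d)$, then
\[
\frac1{R^{n-1}}\int_{B_R}|\Phi(u_R)-\Phi(g(d))|\le\frac CR .
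\]
\end{coro}

What replaces the explicit supersolutions is an inequality about minimal surfaces alone. Let $A$ be the second fundamental form of $M$, with $1/|A|=0$ at singular points. Define the \emph{regularity scale}
\[
\rr(x)=\min\Big\{1,\ \inf_{y\in M}\Big(|x-y|+\frac1{|A|(y)}\Big)\Big\},
\]
and the perimeter deficit $\Df(F)=P(F;B_9)-P(E;B_9)$.

\begin{theorem}\label{stab}
There is a constant $C=C(n)$ such that, for every set $F$ with $F\sd E\Subset B_4$,
\begin{equation}\label{S}
\Big(\int_{F\sd E}\rr^{-3}\,dx\Big)^2\le C\,\Df(F).
\end{equation}
\end{theorem}

The closest earlier result is due to Niu \cite{Niu}. He bounds the unweighted quantity $|F\sd E|^2$ when $M$ is a minimizing cone, with a constant depending on the cone, extending the work of De Philippis and Maggi \cite{DM} on Lawson cones. For our purposes the weight is essential, because $\rr^{-3}$ is the size of $H_3$.

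Our results are local. They do not produce an entire solution with a prescribed singular blow-down. Nor do we prove the converse statement, that every minimizer of $\En_\eps$ is $\eps^2$-close to some minimal hypersurface.

\section{Outline of strategy.}

Write $F_t=\{u>t\}$ and $V_t=\{v_\eps>t\}=\{d>\eps s(t)\}$. By the coarea formula,
\begin{equation}\label{coarea}
\En_\eps(u,\Omega)=\int_{-1}^1P(F_t;\Omega)\,q(t)\,dt+\frac1{2\eps}\int_\Omega\big(\eps|\nabla u|-q(u)\big)^2 ,
\end{equation}
and the last term vanishes for $v_\eps$. We push each $F_t$ back by $\eps s(t)$ along the normals of $M$. This turns $V_t$ into $E$, away from an exceptional region, and turns $F_t$ into a competitor $\tilde F_t$ for $E$.

The push changes the perimeter by terms of order $\eps$ and $\eps^2$. The first-order term nearly cancels upon integration in $t$. This is because of \eqref{center}, and because the last term in \eqref{coarea} forces the sets $\tilde F_t$ to be close to each other. What remains is essentially
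\[
\Df(\tilde F_t)-C\eps^2\int_{\tilde F_t\sd E}\rr^{-3}\ \ge\ \tfrac12\Df(\tilde F_t)-C\eps^4 ,
\]
where we used \eqref{S}. No regularity theory for $u$ enters, and this is why one proof covers all the potentials in \eqref{W}.

At the linear level, \eqref{S} says that positive supersolutions of the Jacobi operator are integrable against $\rr^{-3}$. We prove this, with the slightly larger exponent $3+\eta$, in Section \ref{sec:jac}. It is dual to the fact that positive Jacobi fields grow faster than $\rr^{-1}$ near the singular set. In Section \ref{sec:stab}, the spare $\eta$ drives an induction on scales which yields the nonlinear inequality. Section \ref{sec:geo} collects the geometric tools, and Section \ref{sec:ans} treats the energy.

\section{The geometry of area-minimizing boundaries.}\label{sec:geo}

Put $m=n-1$. Integrals over $\del F$ are taken over the reduced boundary with respect to $\Hm$, and $\nu$ is the inner unit normal. We write $X\lesssim Y$ for $X\le CY$. We use the standard compactness, density and regularity theorems for minimizers and almost minimizers of perimeter \cite{Ma}.

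\subsection{The regularity scale.}
The function $\rr$ is $1$-Lipschitz. It also passes to the limit, locally uniformly, along convergent sequences of minimizers. Indeed, the convergence is smooth near regular points of the limit, and the curvature cannot remain bounded near singular ones. There is $c_1(n)>0$ such that, for every regular point $y\in M\cap B_8$, the set $M\cap B_{c_1\rr(y)}(y)$ is a single graph of small slope. In this ball, $|\nabla^kd|\lesssim_k\rr^{1-k}$.

We call $B_r(x)\subset B_5$ \emph{admissible} if $\rr(x)\le r\le1/10$. In such a ball the truncation in the definition of $\rr$ plays no role, so we may rescale to $r=1$.

We rely on three known results.

\smallskip\noindent(F1) (Cheeger--Naber \cite{CN}; see also \cite{NV}.) For $0<\lambda<1$ we have $|\{\rr<\lambda\}\cap B_6|\lesssim\lambda^7$. In an admissible ball, $|\{\rr<\lambda r\}\cap B_r(x)|\lesssim\lambda^7r^n$.

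\smallskip\noindent(F2) (Bombieri--Giusti \cite{BG}.) The regular part of an area-minimizing boundary in all of $\R^n$ is connected.

\smallskip\noindent(F3) (Simons' inequality for singular links; see Zhu \cite{Z}.) If $\Sigma$ is the link of a nonflat minimizing cone, then for every $\mu<m-1$ there are a smooth domain $\Omega\Subset\reg\Sigma$ and a positive Dirichlet eigenfunction $\omega$ on $\Omega$ with $(\Delta_\Sigma+|A_\Sigma|^2)\omega\ge\mu\omega$.

\smallskip
It follows from (F1) that
\begin{equation}\label{vol}
\int_{B_6}\rr^{-5}\lesssim1,\qquad \int_{B_6\cap\{\rr<\lambda\}}\rr^{-3}\lesssim\lambda^4,\qquad \Hm(M\cap B_5\cap\{\rr<\lambda\})\lesssim\lambda^6 ,
\end{equation}
and that $\int_{B_r(x)}\rr^{-3}\lesssim r^{m-2}$ in admissible balls.

Each connected component of the regular part of a minimizer is stationary by itself, since the singular set has codimension at least seven. It is also real analytic, so two minimizers that agree near a regular point share the whole component through that point.

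\begin{lemma}\label{comp}
There is $\kappa_0(n)>0$ with the following property. Let $B_r(x)$ be admissible, let $G$ minimize perimeter in $B_r(x)$, and let $r/2\le r'\le r$. Then every component of $\reg\del G\cap B_{r'}(x)$ that meets $B_{r'-r/8}(x)$ contains a point where $\rr>\kappa_0r$.
\end{lemma}
\begin{proof}
By monotonicity, the component has area at least $cr^m$ in $B_{r'-r/16}(x)$. By (F1), the part of this ball where $\rr\le\kappa_0r$ is covered by $C\kappa_0^{6-m}$ balls of radius $\kappa_0r$. So $\del G$ has area at most $C\kappa_0^6r^m$ there.
\end{proof}

Set
\[
R(x,r)=\{y\in M\cap B_r(x):\rr(y)\ge\kappa_0r\}.
\]

\begin{lemma}\label{harn}
Let $B_r(x)$ be admissible, let $\psi\ge0$ be superharmonic on $\reg M\cap B_r(x)$, and let $0<\lambda<1$. Then
\[
\psi\ge c(n,\lambda)\inf_{R(x,r)}\psi\qquad\text{on }M\cap B_{3r/4}(x)\cap\{\rr\ge\lambda r\}.
\]
\end{lemma}
\begin{proof}
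Suppose this fails along a sequence, and rescale to $r=1$. The minimizers converge, and the points of failure converge to a regular point of the limit. By Lemma \ref{comp}, a finite chain of small balls in the regular part joins that point to $\{\rr>\kappa_0\}$. The convergence is smooth on the chain, so the weak Harnack inequality along it gives a contradiction.
\end{proof}

\subsection{Comparison of sets in a flat ball.}
For a ball $B$, let
\[
\Df(F;B)=P(F;B)-\inf\{P(F';B):F'\sd F\Subset B\}.
\]
If $0\le\zeta\le1$ is Lipschitz with compact support in $B$, then for all sets $F,F'$,
\begin{equation}\label{cut}
\int_{\del F}\zeta-\int_{\del F'}\zeta\le\Df(F;B)+\int_{F\sd F'}|\nabla\zeta| .
\end{equation}
To see this, replace $F$ by $F'$ in $\{\zeta>\lambda\}$ and integrate in $\lambda$.

For an integrand $K(x,\nu)$ on $B_r(y)\times S^{n-1}$, let $\|K\|$ be its $C^2$ norm after rescaling the ball to unit size.

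The next lemma says that, for near minimizers, every surface integral depends on the set in a Lipschitz way with respect to volume. Its proof combines the selection principle of Cicalese and Leonardi \cite{CL} with the tilt excess relative to a calibration, as used in \cite{FLS}.

\begin{lemma}\label{flat}
There is $\vartheta(n)>0$ with the following property. Let $y\in M$, and suppose that $M$ is a graph of slope at most $\vartheta$ in $B=B_r(y)$. Let $F$ satisfy $|(F\sd E)\cap B|\le\vartheta r^n$.

\emph{(i)} If $K$ is supported over $B_{r/8}(y)$, then for every set $F'$,
\[
\Big|\int_{\del F}K-\int_{\del F'}K\Big|\lesssim\|K\|\Big(\Df(F;B)+\Df(F';B)+\frac{|(F\sd F')\cap B|}r\Big).
\]

\emph{(ii)} If $F\supset E$, and $B',B''$ are balls of radius $r/100$ centered on $M\cap B_{r/10}(y)$, then
\[
|(F\setminus E)\cap B'|\lesssim|(F\setminus E)\cap B''|+r^{1+m/2}\Df(F;B)^{1/2}.
\]
\end{lemma}
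\begin{proof}
Take $r=1$ and $y=0$, and put $\delta=\Df(F;B)$. Fix a cutoff $\zeta$ equal to $1$ on $B_{1/8}$ and supported in $B_{1/4}$. For a Lipschitz unit vector field $\xi$, set
\[
\mathcal X(F)=\int_{\del F}\zeta\,(1-\nu\cdot\xi).
\]
By \eqref{cut} and the divergence theorem, any two sets satisfy
\begin{equation}\label{exc}
\mathcal X(F_1)\le\mathcal X(F_2)+\Df(F_1;B)+C|(F_1\sd F_2)\cap B| .
\end{equation}

We claim that $\xi$ can be chosen, with bounded Lipschitz norm, so that $\mathcal X(F)\lesssim\delta$. If $\delta\ge\vartheta$, a constant field will do, by \eqref{exc} with $F_2=\emptyset$; in this case (ii) is trivial. Suppose then that $\delta<\vartheta$. Let $G$ minimize $P(G;B)+\sqrt\vartheta\,|G\sd F|$ among sets equal to $F$ outside $\overline B_{9/10}$. Then
\[
|G\sd F|\le\delta/\sqrt\vartheta\le\sqrt\vartheta,\qquad\Df(G;B_{9/10})\le\delta .
\]
In $B_{9/10}$ the set $G$ is an almost minimizer with constant $\sqrt\vartheta$, and it is close in volume to a half-space. For small $\vartheta$, its boundary over the tangent disc $D_{1/2}$ is therefore the graph of a function $w$ with small $C^{1,1/4}$ norm.

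Let $\hat w$ solve the minimal surface equation in $D_{1/2}$ with $\hat w=w$ on the boundary. Let $\xi$ be the unit normal of its graph, extended to be constant on vertical lines. Since $\xi$ is a calibration, and the area integrand is uniformly convex on bounded gradients,
\begin{equation}\label{ww}
\mathcal X(G)+c\int_{D_{1/2}}|\nabla(w-\hat w)|^2\le2\,\Df(G;B_{9/10})\le2\delta .
\end{equation}
Together with \eqref{exc}, this proves the claim.

(i) By \eqref{exc} again, $\mathcal X(F')\lesssim\delta+\Df(F';B)+|(F\sd F')\cap B|$. Extend $K$ to be $1$-homogeneous in $\nu$, and put $Y(x)=\del_\nu K(x,\xi(x))$. Then
\[
|K(x,\nu)-Y(x)\cdot\nu|\lesssim\|K\|\,\zeta\,(1-\nu\cdot\xi).
\]
Also, $\int_{\del F}Y\cdot\nu$ and $\int_{\del F'}Y\cdot\nu$ differ by at most $\int_{F\sd F'}|\dv Y|$. This gives (i).

(ii) Since $E$ is minimizing, we may replace $G$ by $G\cup E$. If $M$ is the graph of $f$, the maximum principle shows that $\hat w-f$ has one sign. It solves a linear uniformly elliptic equation, so it obeys Harnack's inequality. By \eqref{ww}, $\|w-\hat w\|_{L^1}\lesssim\sqrt\delta$. Since $|G\sd F|\lesssim\delta$, (ii) follows.
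\end{proof}

\section{Supersolutions for the Jacobi operator.}\label{sec:jac}

Fix $\eta=1/(2m)$. The goal of this section is a weighted weak Harnack inequality.

\begin{prop}\label{lin}
There are dimensional constants $\kappa\in(0,\kappa_0/4)$ and $C_0$ with the following property. Let $B_1$ be a rescaled admissible ball. Let $\varphi\ge0$ be locally integrable, with $\Delta\varphi+|A|^2\varphi\le0$ in the sense of distributions on $\reg M\cap B_{3/4}$. Then
\[
\int_{M\cap B_{1/3}}\varphi\,\rr^{-3-\eta}\le C_0\int_{M\cap B_{1/2}\cap\{\rr>\kappa\}}\varphi .
\]
\end{prop}

We will test $\varphi$ against a solution of a slightly weaker equation, for which we need a lower bound. Growth estimates of the following kind go back to Simon \cite{Si}; see also \cite{ZW,CMS}. We need one that survives a small decrease of the potential.

\begin{lemma}\label{growth}
There is $\beta(n)\in(0,1)$ with the following property. Let $y\in\reg M$, let $B_r(y)$ be admissible, and let $\psi>0$ solve $\Delta\psi+\beta|A|^2\psi=0$ on $\reg M\cap B_r(y)$. Then
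\[
\psi(y)\ge c(n)\Big(\frac r{\rr(y)}\Big)^{1+\eta}\inf_{R(y,r)}\psi .
\]
\end{lemma}
\begin{proof}
Let $\iota(\rho)=\inf_{R(y,\rho)}\psi$, and let $\Theta(\rho)$ be the area ratio of $M$ in $B_\rho(y)$.

\emph{Claim.} There are $\beta<1$ and $\lambda_0>0$ such that, if $\rho\le r$, $\rr(y)\le\lambda_0\rho$ and $\Theta(\rho)-\Theta(\lambda_0\rho)\le\lambda_0$, then
\[
\iota(\lambda\rho)\ge\lambda^{-1-\eta}\iota(\rho)\qquad\text{for some }\lambda\in[\lambda_0,1/4].
\]

Suppose this fails for $\lambda_0=1/j$ and $\beta=1-1/j$, for every $j$. Rescale to $\rho=1$ and $y=0$. A subsequence of the minimizers converges in $B_1$ to a cone that is singular at the origin. In particular $m\ge7$. By Lemma \ref{comp}, there is a point $z_0\in B_1$ of the cone with $\rr(z_0)>\kappa_0$. Normalize $\psi_j=1$ at points converging to $z_0$, so that $\iota_j(1)\le1$. By (F2) and Harnack's inequality, $\psi_j$ converges to a positive Jacobi field $\psi$ on the regular part of the cone in $B_1$.

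Let $\gamma=1+1/m$. Then $\gamma(m-2-\gamma)<m-1$. Take $\omega$ from (F3) with $\mu=\gamma(m-2-\gamma)$, and set $f(\rho)=\int_\Omega\psi(\rho\,\cdot)\,\omega$. Green's formula gives
\[
f''+\frac{m-1}\rho f'+\frac{\gamma(m-2-\gamma)}{\rho^2}f\le0,
\qquad\text{that is,}\qquad\big(\rho^{m-1-2\gamma}(\rho^\gamma f)'\big)'\le0 .
\]
As $m-1-2\gamma\ge1$ and $f>0$ on $(0,1)$, the function $\rho^\gamma f$ is nonincreasing. Harnack's inequality on the cone is scale invariant. Hence $\psi\ge c\lambda^{-\gamma}$ on the closure of $R(0,\lambda)$ for all $\lambda\le1/4$, with $c$ independent of $\lambda$. Choose $\lambda$ with $c\lambda^{-\gamma}>2\lambda^{-1-\eta}$. Then $\iota_j(\lambda)\ge\lambda^{-1-\eta}\iota_j(1)$ for large $j$, a contradiction. The claim is proved.

Now start from $\rho=r$, and repeat the following step while $\rr(y)\le\lambda_0\rho$. If the claim applies, replace $\rho$ by $\lambda\rho$. Otherwise replace $\rho$ by $\lambda_0\rho$; by Lemma \ref{harn}, $\iota$ then loses at most a fixed factor. The second alternative lowers $\Theta$ by $\lambda_0$, so it occurs a bounded number of times. We stop with $\rr(y)\le\rho<\rr(y)/\lambda_0$ and $\iota(\rho)\ge c(r/\rho)^{1+\eta}\iota(r)$. One more application of Lemma \ref{harn} gives $\psi(y)\ge c\,\iota(\rho)$.
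\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
There is $\kappa_1\in(0,\kappa_0/100)$ such that, for $y\in\reg M\cap B_{1/2}$ with $\rr(y)\le\kappa_1$,
\begin{equation}\label{Alow}
\int_{M\cap B_{c_1\rr(y)/2}(y)}|A|^2\ge c\,\rr(y)^{m-2}.
\end{equation}
Otherwise, blowing up by $\rr(y)$ would give an entire minimizer that is not a hyperplane but is flat on an open set. This contradicts (F2) and analyticity.

Choose a Lipschitz function $0\le f\le1$ that equals $1$ where $\rr\ge2\kappa_1$ and vanishes where $\rr\le\kappa_1$. Exhaust $\reg M\cap B_{1/2}$ by smooth domains $\Omega_k$, and solve
\[
-\Delta\psi_k-\beta|A|^2\psi_k=f\quad\text{in }\Omega_k,\qquad\psi_k=0\quad\text{on }\del\Omega_k .
\]
Since $M$ is stable and $\beta<1$, the operator is uniformly coercive. So the $\psi_k$ are nonnegative and bounded in $H^1$, and they increase to a solution $\psi$. In Green's formula for $\varphi$ and $\psi_k$ the boundary term has a sign, and we get $\int_{\Omega_k}\varphi\,(-\Delta-|A|^2)\psi_k\ge0$. Letting $k\to\infty$,
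\begin{equation}\label{dual}
(1-\beta)\int_{M\cap B_{1/2}}|A|^2\psi\varphi\le\int_{M\cap B_{1/2}}f\varphi .
\end{equation}

Let $y\in\reg M\cap B_{2/5}$ with $\rr(y)\le\kappa_1/2$. Around each point of $R(y,1/20)$ we have $-\Delta\psi\ge1$ on a regular ball of fixed size, so $\psi\ge c$ on $R(y,1/20)$. By Lemma \ref{harn}, $\psi$ is positive on $\reg M\cap B_{\kappa_1/2}(y)$, and $\psi\ge c$ on $R(y,\kappa_1/2)$. As $f=0$ in $B_{\kappa_1/2}(y)$, Lemma \ref{growth} gives
\[
\psi(y)\ge c\,\rr(y)^{-1-\eta}.
\]

Cover $\reg M\cap B_{1/3}\cap\{\rr\le\kappa_1/4\}$ by balls $B=B_{c_1\rr(y)/2}(y)$, centered in this set, with bounded overlap. The function $\varphi$ is superharmonic. By \eqref{Alow} and the weak Harnack inequality,
\[
\int_{M\cap B}|A|^2\psi\varphi\gtrsim\rr(y)^{m-3-\eta}\inf_{M\cap B}\varphi\gtrsim\int_{M\cap B}\varphi\,\rr^{-3-\eta}.
\]
Sum over the balls, use \eqref{dual}, and take $\kappa=\kappa_1/8$.
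\end{proof}

\section{The weighted stability inequality.}\label{sec:stab}

We now prove Theorem \ref{stab}. We have $\Df(F\cup E)+\Df(F\cap E)\le\Df(F)$, both terms on the left are nonnegative, and the problem is symmetric under taking complements. So we may assume $F\supset E$. It suffices to show that
\begin{equation}\label{tau}
\tau\int_{F\setminus E}\rr^{-3}\le\Df(F)+C\tau^2\qquad\text{for all }\tau>0 .
\end{equation}
By \eqref{vol}, only small $\tau$ need be considered.

Let $G$ minimize
\[
\Df(G)-\tau\,a(G),\qquad a(G):=\int_{(G\setminus E)\cap B_4}\rr^{-3},
\]
among sets $G\supset E$ that agree with $E$ outside $\overline B_6$. Then \eqref{tau} will follow from $a(G)\lesssim\tau$.

Comparing $G$ with $E$ gives
\begin{equation}\label{DG}
\Df(G)\le\tau\,a(G)\lesssim\tau .
\end{equation}
Comparing $G$ with $G'\cup E$, and using the minimality of $E$, gives
\begin{equation}\label{almost}
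P(G;B_6)\le P(G';B_6)+\tau\int_{G\setminus G'}\rr^{-3}\qquad\text{whenever }G'\sd G\Subset B_6 .
\end{equation}
Thus $G$ is an almost minimizer, and outward variations never decrease its perimeter.

For an admissible ball $B=B_r(x)$, we measure the size of $G\setminus E$ in the regular region only:
\[
\mathfrak m(B)=r^{-3}\,\big|(G\setminus E)\cap B\cap\{\rr\ge\kappa r\}\big| .
\]

\begin{lemma}\label{step}
Let $C_1=2C_0$. For each $\lambda\in(0,1/8)$ there is $a_0(n,\lambda)>0$ with the following property. If $B=B_r(x)$ is admissible, $\tau\le a_0r^2$ and $\mathfrak m(B)\le a_0r^{m-2}$, then
\begin{equation}\label{stepineq}
\int_{(G\setminus E)\cap B_{r/4}(x)\cap\{\rr\ge\kappa\lambda r\}}\rr^{-3}\Big(\frac r\rr\Big)^\eta\le C_1\,\mathfrak m(B).
\end{equation}
\end{lemma}
\begin{proof}
Rescale to $B=B_1$, which replaces $\tau$ by $\tau/r^2$. Suppose that there are $E_j,G_j$ with $\tau_j\to0$ and $\mathfrak m_j\to0$ for which the left side $N_j$ of \eqref{stepineq} exceeds $C_1\mathfrak m_j$.

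By \eqref{almost}, subsequences converge to minimizers $E_\infty$ and $G_\infty$, which agree on $B_1\cap\{\rr>\kappa\}$. Apply Lemma \ref{comp} to both of them. By unique continuation, they agree in $B_{7/8}$. Hence, on compact subsets of $B_{7/8}\cap\{\rr>0\}$, the set $G_j\setminus E_j$ is the region between $M_j$ and the normal graph of a function $w_j\ge0$, and $w_j\to0$ in $C^1$.

By \eqref{almost} for outward variations, $w_j$ is a weak supersolution of a linear elliptic equation whose coefficients converge uniformly to those of the Jacobi operator. By Lemma \ref{comp}, each component of $\reg M_\infty\cap B_{7/8}$ that meets $B_{3/4}$ enters $\{\rr>\kappa\}$. There, $w_j/N_j$ is bounded in $L^1$. The weak Harnack inequality then bounds $w_j/N_j$ in $L^1_{\rm loc}(\reg M_\infty\cap B_{3/4})$.

Being nonnegative supersolutions, these functions are also bounded in $W^{1,p}_{\rm loc}$ for some $p>1$. A subsequence therefore converges in $L^1_{\rm loc}$ to a supersolution $\varphi\ge0$ of the Jacobi equation, which satisfies
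\[
\int_{M_\infty\cap B_{1/3}}\varphi\,\rr^{-3-\eta}\ge1,\qquad\int_{M_\infty\cap B_{1/2}\cap\{\rr>\kappa\}}\varphi\le\frac1{C_1}.
\]
This contradicts Proposition \ref{lin}.
\end{proof}

\begin{lemma}\label{ind}
There are dimensional constants $C_2,C_3$ such that, with $\rr_*=C_3\sqrt\tau$, every admissible ball $B=B_r(x)$ satisfies
\begin{equation}\label{indineq}
\int_{(G\setminus E)\cap B_{r/8}(x)\cap\{\rr\ge\rr_*\}}\rr^{-3}\le C_2\,\mathfrak m(B).
\end{equation}
\end{lemma}
\begin{proof}
We fix $\lambda=\lambda(n)$ below. Let $a_0$ be given by Lemma \ref{step}, and put $C_3=2/\sqrt{a_0}$. If $r<\rr_*/2$, the left side of \eqref{indineq} is zero. We argue by induction: assuming \eqref{indineq} at radius $\lambda r$, we prove it at radius $r\ge\rr_*/2$. Note that $\tau\le a_0r^2$ for such $r$.

If $\mathfrak m(B)>a_0r^{m-2}$, the left side is at most $Cr^{m-2}\le(C/a_0)\,\mathfrak m(B)$.

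Otherwise Lemma \ref{step} applies. The region $\{\rr\ge\lambda r\}$ then contributes at most $2C_1\mathfrak m(B)$. Cover the rest of $B_{r/8}(x)$ by balls $B_{\lambda r/8}(x_i)$ with $x_i\in B_{r/8}(x)$ and $\rr(x_i)<\lambda r$, in such a way that the admissible balls $B^i=B_{\lambda r}(x_i)$ have bounded overlap. We have $\rr\le2\lambda r$ on $B^i$, so \eqref{stepineq} gives
\[
\sum_i\mathfrak m(B^i)\le C(n)\,\lambda^\eta\,C_1\,\mathfrak m(B).
\]
Fix $\lambda$ so that the right side is at most $\mathfrak m(B)/2$. By the induction hypothesis, the left side of \eqref{indineq} is at most $(2C_1+C_2/2)\,\mathfrak m(B)$. So $C_2=\max\{4C_1,C/a_0\}$ will do.
\end{proof}

It remains to control the largest scale.

\begin{lemma}\label{top}
For small $\tau$, we have $\big|(G\setminus E)\cap B_5\cap\{\rr\ge\kappa/10\}\big|\lesssim\Df(G)^{1/2}$.
\end{lemma}
\begin{proof}
Suppose that the inequality fails, with constants tending to infinity, along a sequence with $\tau_j\to0$. By \eqref{DG}, a limit $G_\infty$ is a minimizer in $B_9$, and it agrees with $E_\infty$ outside $\overline B_6$. A stationary varifold cannot have compact support. So every regular component of either boundary leaves $\overline B_6$, and $G_\infty=E_\infty$ by unique continuation.

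By \eqref{almost} and the density estimates, the sets in the statement are covered, for large $j$, by a fixed finite family of small balls along $\reg M_\infty$. Each of these balls is joined, by a fixed finite chain along $\reg M_\infty$, to a ball outside $\overline B_6$, in which $G_j=E_j$. Lemma \ref{flat}(ii), applied along the chains, gives the inequality with a constant independent of $j$. This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{stab}]
Cover $B_4\cap\{\rr\le1/10\}$ by boundedly many balls $B_{1/80}(x)$ centered in this set. Lemmas \ref{ind} and \ref{top}, together with \eqref{vol} and \eqref{DG}, give
\[
a(G)\lesssim\Df(G)^{1/2}+\rr_*^4\lesssim\big(\tau\,a(G)\big)^{1/2}+\tau^2 .
\]
Hence $a(G)\lesssim\tau$.
\end{proof}

\section{The ansatz. Minimality and optimality.}\label{sec:ans}

From now on, constants may also depend on $\alpha$ and $\Lambda$. We may assume that $\eps$ is small, since otherwise \eqref{mainineq} is trivial. We keep the notation $F_t,V_t$ of Section 2. We write $\mathcal Q$ for the last term of \eqref{coarea} over $B_1$. For sets that agree outside a compact subset of $B_2$, we put $P[F:F']=P(F;B_2)-P(F';B_2)$. Then
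\begin{equation}\label{diff}
\En_\eps(u,B_1)-\En_\eps(v_\eps,B_1)=\int_{-1}^1P[F_t:V_t]\,q\,dt+\mathcal Q .
\end{equation}

Let $\sigma(t)=1+|s(t)|$. By \eqref{W}, all the moments $\int\sigma^kq$ are finite, and
\begin{equation}\label{tail}
\int_t^1\sigma q\lesssim\sigma(t)q(t)^2\quad(t\ge-\tfrac12),\qquad\int_{-1}^t\sigma q\lesssim\sigma(t)q(t)^2\quad(t\le\tfrac12).
\end{equation}
There is also an interval $J\supset[-\frac12,\frac12]$ with
\[
\int_Jsq=0,\qquad\int_{(-1,1)\setminus J}q\le\eps^4,\qquad\sup_J\sigma\le L:=C\log(1/\eps).
\]
If $\alpha<2$, one takes $J=(-1,1)$. For $t\in J$ we write $h=h_t=\eps s(t)$. We put $\ell=\eps^{2/3}$, so that $\eps L/\ell\to0$ as $\eps\to0$.

We will use the following standard fact. A point of $M$ that is nearest to some point off $M$ is regular. Along a distance-minimizing normal segment, the factors $1-zk_j$ are nonnegative, where the $k_j$ are the principal curvatures. Since $\sum k_j=0$, the inequality of arithmetic and geometric means gives
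\begin{equation}\label{HK}
\prod_j(1-zk_j)\le1 .
\end{equation}
In particular, $P(V_t;B_2)\le C$ for every $t$.

\subsection{Pushing back the level sets.}
Fix a small dimensional constant $c_0$. By Vitali's lemma, there are points $y_i\in M\cap B_5$ with $\rr(y_i)\ge\ell$ such that the balls $\mathsf B_i=B_{r_i}(y_i)$, $r_i=c_0\rr(y_i)$, have the following properties:
\begin{itemize}
\item the balls $\frac14\mathsf B_i$ cover $M\cap B_5\cap\{\rr\ge\ell\}$, and the balls $\frac1{20}\mathsf B_i$ are disjoint;
\item the balls $200\mathsf B_i$ have bounded overlap, and intersecting ones have comparable radii;
\item in $200\mathsf B_i$, the function $d$ is smooth and $M$ is a graph of slope at most $\vartheta$.
\end{itemize}
By \eqref{vol}, $\sum_ir_i^{m-4}\lesssim1$.

Fix a small $\vartheta'(n)$, and call $i$ \emph{bad} if
\[
\int_{-1/2}^{1/2}|(F_t\sd E)\cap21\mathsf B_i|\,dt\ge\vartheta'r_i^n ,
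\]
and \emph{good} otherwise. If $i$ is bad, then $21\mathsf B_i$ meets $B_1$. Set
\[
\mathcal N=\eps^2+\sum_{i\text{ bad}}r_i^{m-2}.
\]

Take cutoffs $a_i$ supported in $\mathsf B_i$ and equal to $1$ on $\frac12\mathsf B_i$, and define
\[
X=\Big(1-\prod_{i\text{ good}}(1-a_i)\Big)\nabla d .
\]
Let $\Psi_h$ be the flow of $X$. It moves points along the normal lines of $M$, with speed at most one. For $t\in J$ we set
\[
\tilde F_t=\Psi_{-h}(F_t),\qquad\tilde V_t=\Psi_{-h}(V_t).
\]
These two sets agree outside $B_{5/4}$.

Call a good index $i$ with $y_i\in B_{9/2}$ \emph{pure} if $M\cap23\mathsf B_i$ is covered by the balls $\frac14\mathsf B_j$ with $j$ good, and \emph{impure} otherwise. If $i$ is pure, then $X=\nabla d$ near $M\cap23\mathsf B_i$, and $\tilde V_t=E$ in $22\mathsf B_i$. If $i$ is impure, then $23\mathsf B_i$ either meets a bad ball or contains a point with $\rr<\ell$. By (F1), and because $\ell^4\le\eps^2$,
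\begin{equation}\label{impure}
\sum_{i\text{ impure}}r_i^{m-2}\lesssim\mathcal N .
\end{equation}

Let $I$ be the set of good $i$ for which $2\mathsf B_i$ meets $B_{5/4}$. We have $200\mathsf B_i\subset B_2$ for all $i\in I$ and for all bad $i$.

\begin{lemma}\label{back}
For a suitable constant $C_4$, the number
\[
\delta_t:=P[\tilde F_t:\tilde V_t]+C_4(h^2\mathcal N+\eps^4)
\]
is nonnegative for a.e.\ $t\in J$, and
\begin{equation}\label{del}
\int_{(\tilde F_t\sd E)\cap B_2}\rr^{-3}\lesssim\sqrt{\delta_t},\qquad\sum_{i\in I}\Df(\tilde F_t;200\mathsf B_i)\lesssim\delta_t,\qquad|F_t\sd V_t|^2\lesssim\delta_t .
\end{equation}
Moreover, if $D=\int_J\delta_t\,q\,dt$, then
\begin{equation}\label{N}
\mathcal N\lesssim\eps^2+\sqrt D .
\end{equation}
\end{lemma}
\begin{proof}
In $B_{7/2}$, the boundary of $\tilde V_t$ lies in a normal graph $\{y+z(y)\nu(y)\}$ over $\reg M$, with $z$ between $0$ and $h$. The function $z$ vanishes on the balls $\frac14\mathsf B_j$ with $j$ good, and it is locally constant away from the balls $2\mathsf B_j$ with $j$ good. On the latter balls, $|\nabla z|\lesssim|h|/r_j$. So \eqref{impure} gives $\int|\nabla z|^2\lesssim h^2\mathcal N$. By \eqref{HK}, the area element of the graph is at most $1+C|\nabla z|^2$ at the points that contribute to $\del\tilde V_t$.

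Outside $B_2$ there are no bad balls, so in $B_4\setminus B_2$ we have $z\ne0$ only where $\rr<\ell$. That part of $M$ has area $O(\ell^6)=O(\eps^4)$. Averaging over radii, we find $\rho\in(\frac52,\frac72)$ such that
\[
P(\tilde V_t;B_\rho)+\Hm\big(\del B_\rho\cap(\tilde V_t\sd E)\big)\le P(E;B_\rho)+C(h^2\mathcal N+\eps^4).
\]
Let $\hat F$ be the set equal to $\tilde F_t$ in $B_\rho$ and to $E$ outside. Then $0\le\Df(\hat F)\le\delta_t$ if $C_4$ is large.

The first inequality in \eqref{del} is now Theorem \ref{stab}. For the second, split the balls into boundedly many disjoint subfamilies. Improvements of $\hat F$ in disjoint balls can be made simultaneously, and together they cannot gain more than $\Df(\hat F)$. For the third, note that $z\neq0$ only on a set of area $O(\mathcal N)$, so that
\[
|F_t\sd V_t|\lesssim|(\tilde F_t\sd E)\cap B_2|+|(\tilde V_t\sd E)\cap B_2|\lesssim\sqrt{\delta_t}+|h|\mathcal N ,
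\]
and that $\mathcal N\lesssim1$.

Finally, in $22\mathsf B_i$ the flow changes $E$ by a volume $O(|h|r_i^m)=o(r_i^n)$. So every bad $i$ satisfies
\[
r_i^{m-2}\lesssim\int_{-1/2}^{1/2}\int_{(\tilde F_t\sd E)\cap22\mathsf B_i}\rr^{-3}\,dx\,dt .
\]
Summing over $i$ and using \eqref{del} gives \eqref{N}.
\end{proof}

For $i\in I$, put
\[
e_i(t)=\Df(\tilde F_t;200\mathsf B_i)+r_i^{-1}|(\tilde F_t\sd E)\cap200\mathsf B_i| .
\]
Apply Lemma \ref{flat}(i) with $F=E$. For integrands $K$ supported over $25\mathsf B_i$, this and \eqref{del} give
\begin{equation}\label{ei}
\Big|\int_{\del\tilde F_t}K-\int_MK\Big|\lesssim\|K\|\,e_i(t),\qquad\sum_{i\in I}r_i^{-2}e_i(t)\lesssim\ell^{-2}\delta_t+\sqrt{\delta_t}.
\end{equation}

\subsection{The pushed level sets are close to each other.}
Choose $t_0\in[-\frac14,\frac14]$ such that $\delta_{t_0}\lesssim D$, $|\{u=t_0\}|=0$, and \eqref{del} holds at $t_0$. Below, $o(1)$ denotes quantities that tend to zero with $\eps$, uniformly in $E$ and $u$.

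\begin{lemma}\label{gap}
Let
\[
\mathcal G=\int_J|h|\sum_{i\in I}r_i^{-2}\,|(\tilde F_t\sd\tilde F_{t_0})\cap20\mathsf B_i|\;q\,dt .
\]
For every $\gamma>0$,
\[
\mathcal G\le\gamma\mathcal Q+C_\gamma\big(\eps^4+o(1)(D+\mathcal Q)\big)+C\eps^2\sqrt D .
\]
\end{lemma}
\begin{proof}
Let $\phi=\eps s(u)$, and let $U_t$ be the set where $u$ lies between $t_0$ and $t$. On almost every normal line, $u$ is absolutely continuous. Suppose that $x\in\tilde F_t\sd\tilde F_{t_0}$ lies on such a line. Then $k\mapsto\phi(\Psi_kx)-k$ vanishes at some $k$ between $h_{t_0}$ and $h_t$. In other words, $x=\Psi_{-\phi(x')}(x')$ for some $x'\in U_t$.

When an orbit is parametrized by time, the map $x'\mapsto x$ has derivative $1-X\cdot\nabla\phi$. At zeros of $X$ it is the identity. The flow has Jacobian $1+o(1)$, so the one-dimensional area formula gives
\begin{align}
|(\tilde F_t\sd\tilde F_{t_0})\cap20\mathsf B_i|&\lesssim\int_{U_t\cap21\mathsf B_i}|1-X\cdot\nabla\phi|\notag\\
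&\le\int_{U_t\cap21\mathsf B_i}\big|1-|\nabla\phi|\big|+\eps\Big|\int_{t_0}^t\frac{Y_i(t')}{q(t')}\,dt'\Big| .\label{gap1}
\end{align}
Here
\[
Y_i(t)=\int_{\del F_t}b_i\,(1-X\cdot\nu)\ge0 ,
\]
and $b_i$ is a cutoff equal to $1$ on $21\mathsf B_i$ and supported in $22\mathsf B_i$.

Pull back the integral $Y_i(t)$ by $\Psi_h$. It becomes $\int_{\del\tilde F_t}K$ with $\|K\|\lesssim1$. If $i$ is pure, then $K$ vanishes on $M$, because $\Psi_h(M)$ is locally a level set of $d$, with normal $X$. If $i$ is impure, then $\int_MK\lesssim r_i^m$. So \eqref{ei} and \eqref{impure} give
\begin{equation}\label{Y}
\sum_{i\in I}r_i^{-2}Y_i(t)\lesssim\ell^{-2}\delta_t+\sqrt{\delta_t}+\mathcal N .
\end{equation}
By \eqref{cut} with $F'=\emptyset$, we have $P(F_t;21\mathsf B_i)\lesssim r_i^m+\Df(\tilde F_t;200\mathsf B_i)$. Hence
\begin{equation}\label{Per}
\sum_{i\in I}r_i^{-4}P(F_t;21\mathsf B_i)\lesssim1+\ell^{-4}\delta_t .
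\end{equation}

Put $\omega=\sum_{i\in I}r_i^{-2}1_{21\mathsf B_i}$. Inserting \eqref{gap1} in $\mathcal G$, and using Fubini's theorem and \eqref{tail}, we obtain
\[
\mathcal G\lesssim\eps\int_{\{u\in J\}}\omega\,\sigma(u)\,q(u)^2\,\big|1-|\nabla\phi|\big|\,dx+\eps^2\int_J\sigma\sum_{i\in I}r_i^{-2}Y_i\;q\,dt .
\]
By \eqref{Y} and \eqref{N}, the second term is at most $o(1)D+C\eps^2\sqrt D+C\eps^4$.

For the first term, note that $\int_{\{u\in J\}}q(u)^2(1-|\nabla\phi|)^2\le2\eps\mathcal Q$, since $u=v_\eps$ outside $B_1$. So its contribution to $\mathcal G$ is at most
\[
\gamma\mathcal Q+C_\gamma\,\eps^3\int_{\{u\in J\}}\omega^2\sigma(u)^2q(u)^2\,dx .
\]
Now use $1\le2|\nabla\phi|+(1-|\nabla\phi|)^2$, the coarea formula and \eqref{Per}. They bound the last integral by
\[
C\eps\big(1+L^2\ell^{-4}(D+\mathcal Q)\big).
\]
Since $\eps^4L^2\ell^{-4}\to0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
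The tangential Jacobian of $\Psi_h$ has the form
\[
1+h\,T(x,\nu)+h^2K_h(x,\nu),\qquad T=\dv X-\nu\cdot(\nabla X)\nu .
\]
Both $T$ and $K_h$ vanish outside the good balls. On $2\mathsf B_i$ they satisfy $\|T\|\lesssim r_i^{-1}$ and $\|K_h\|\lesssim r_i^{-2}$.

Let $\{\theta_i\}_{i\in I}$ be a partition of unity on $\bigcup_I\mathsf B_i$, subordinate to the balls $2\mathsf B_i$, with scale-invariant bounds. Put $T_i(F)=\int_{\del F}\theta_iT$ and $K_i(F)=\int_{\del F}\theta_iK_h$. Then
\[
P[F_t:V_t]=P[\tilde F_t:\tilde V_t]+\sum_{i\in I}\Big(h\big(T_i(\tilde F_t)-T_i(\tilde V_t)\big)+h^2\big(K_i(\tilde F_t)-K_i(\tilde V_t)\big)\Big).
\]

In the sum we may replace $\tilde V_t$ by $E$, at a cost $O(h^2\mathcal N)$. Indeed, the two sets coincide in $2\mathsf B_i$ when $i$ is pure. When $i$ is impure, $\del\tilde V_t$ is a normal graph there with $|z|+r_i|\nabla z|\lesssim|h|$, so the $i$-th term changes by $O(h^2r_i^{m-2})$. We then bound the terms $K_i$ by \eqref{ei}, and arrive at
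\begin{equation}\label{level}
P[F_t:V_t]\ge\delta_t+h\sum_{i\in I}\big(T_i(\tilde F_t)-T_i(E)\big)-Ch^2\big(\mathcal N+\ell^{-2}\delta_t+\sqrt{\delta_t}\big)-C\eps^4 .
\end{equation}

Multiply by $q$ and integrate over $J$. Since $\int_Jhq=0$, we may replace $T_i(E)$ by $T_i(\tilde F_{t_0})$.

The sets $F_t$ are nested, so a good $i$ satisfies $|(F_{t_0}\sd E)\cap21\mathsf B_i|\le4\vartheta'r_i^n$. If $\vartheta'$ is small, Lemma \ref{flat}(i) therefore applies in $20\mathsf B_i$ with $F=\tilde F_{t_0}$ and $F'=\tilde F_t$. With \eqref{del}, it gives
\[
\sum_{i\in I}|T_i(\tilde F_t)-T_i(\tilde F_{t_0})|\lesssim\ell^{-1}(\delta_t+\delta_{t_0})+\sum_{i\in I}r_i^{-2}|(\tilde F_t\sd\tilde F_{t_0})\cap20\mathsf B_i| .
\]
Using \eqref{N} and $\eps L/\ell\to0$, we deduce from \eqref{level} that
\[
\int_JP[F_t:V_t]\,q\,dt\ge(1-o(1))D-C\mathcal G-C\eps^2\sqrt D-C\eps^4 .
\]

For $t\notin J$ we simply use $P[F_t:V_t]\ge P(F_t;B_2)-C$. Insert both estimates in \eqref{diff}, and apply Lemma \ref{gap} with a small fixed $\gamma$. For small $\eps$ we obtain
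\begin{equation}\label{final}
\En_\eps(u,B_1)-\En_\eps(v_\eps,B_1)\ge\tfrac12(D+\mathcal Q)+\int_{(-1,1)\setminus J}P(F_t;B_2)\,q\,dt-C\eps^4 .
\end{equation}
By \eqref{del}, $\int_{-1}^1|F_t\sd V_t|^2q\,dt\lesssim D+\eps^4$. This proves \eqref{mainineq}.

Finally,
\begin{equation}\label{L1}
\int_{B_1}|\Phi(u)-\Phi(v_\eps)|=\int_{-1}^1|F_t\sd V_t|\,q\,dt ,
\end{equation}
so \eqref{rate} follows from \eqref{mainineq} and the Cauchy--Schwarz inequality. \qed

\subsection{Proof of Proposition \ref{sharp}.}
Choose a smooth function $\zeta$, supported in a small disc of $\reg M\cap B_1$, with $\int_M\zeta H_3\ne0$. Extend it to be constant along normals. Let $Z$ be a vector field, supported in a small ball contained in $B_1$, that equals $\zeta\nabla d$ near $M$. Put
\[
T^Z(F)=\int_{\del F}\dv Z-\nu\cdot(\nabla Z)\nu .
\]

For $u=u_\eps$, each of the three terms $D$, $\mathcal Q$ and $\int_{(-1,1)\setminus J}P(F_t;B_2)\,q\,dt$ in \eqref{final} is $O(\eps^4)$. By \eqref{N}, no ball near the support of $Z$ is bad when $\eps$ is small. So, if that support is small enough, $X=\nabla d$ and $\tilde V_t=E$ in a fixed ball around it. Apply Lemma \ref{flat}(i) to $E$ and $\tilde F_t$ in this ball. For each fixed smooth integrand $K$ supported over a neighborhood of the support of $Z$, we get
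\begin{equation}\label{KK}
\Big|\int_{\del F_t}K-\int_{\del V_t}K\Big|\le C_K\big(\delta_t+|F_t\sd V_t|\big)\qquad\text{for a.e.\ }t\in J .
\end{equation}

Put $a=\sqrt\eps\,|\nabla u|$, $b=q(u)/\sqrt\eps$ and $\nu=\nabla u/|\nabla u|$. Stationarity of $u$ under the flow of $Z$ reads
\[
\int_{-1}^1T^Z(F_t)\,q\,dt=\int a(a-b)\,\nu\cdot(\nabla Z)\nu-\frac12\int(a-b)^2\dv Z .
\]
We have $\int(a-b)^2=2\mathcal Q=O(\eps^4)$. Moreover, $\int a^2|\nu\cdot(\nabla Z)\nu|^2\to0$. This follows from $a^2\le2ab+(a-b)^2$, the coarea formula and \eqref{KK}, because $\nu\cdot(\nabla Z)\nu=0$ on $M$. Hence the right side is $o(\eps^2)$.

On the other hand, for $t\in J$,
\[
T^Z(V_t)=\frac{d}{dh}\int_M\zeta\prod_j(1-hk_j)=-h\int_M\zeta|A|^2-h^2\int_M\zeta H_3+O(|h|^3).
\]
Integrating in $t$ and using $\int_Jsq=0$,
\[
\int_JT^Z(V_t)\,q\,dt=-\eps^2\Big(\int_{-1}^1s^2q\,dt\Big)\int_M\zeta H_3+o(\eps^2).
\]
Comparing the two computations through \eqref{KK} gives $\int_J|F_t\sd V_t|\,q\,dt\ge c\eps^2$ for small $\eps$. By \eqref{L1}, this is the assertion. \qed

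\end{document}
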